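\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=black]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\oH}{\overline{H}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\one}{\mathbf{1}}
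\newcommand{\Ent}{\operatorname{Ent}}

\title{Localization of generalized directed polymers for the KPZ equation with a convex Hamiltonian}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Bakhtin and Khanin attached a directed polymer to the equation
$\partial_t h-\frac12\Delta h=H(\nabla h)+\beta\dot W$ with a general convex Hamiltonian $H$. They
conjectured that it is localized in dimensions one and two, and in higher dimensions when the forcing
is strong. We take $H$ with Hessian bounded above and below, and a Gaussian noise that is white in
time. We prove localization for $d=1$ and all $\beta>0$, and for every $d$ and large $\beta$, at every
slope of the initial plane. For $d=2$ we prove it for all $\beta>0$ and all slopes outside a closed
null set, which is empty for the convex anisotropic KPZ equation. No Cole--Hopf transform is
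available. Instead, we show that a polymer that is not localized satisfies a moment bound uniform in
time, and we then rule out such a bound.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Our subject is the \textit{KPZ equation with a general Hamiltonian}, started from a plane of slope
$p\in\R^d$ at time $-T$:
\begin{equation}\label{E:KPZ}
\begin{cases}
\dfrac{\partial h}{\partial t}(t,x)-\dfrac12\Delta h(t,x)=H(\nabla h(t,x))+\beta\,\dot W(t,x), & x\in\R^d,\ -T<t\le0,\\[1ex]
h(-T,x)=p\cdot x.
\end{cases}
\end{equation}
Here $\beta>0$. The forcing is $\dot W(-r,x)=\int\phi(x-z)\,\omega(r,z)\ud z$, where $\omega$ is a
space-time white noise on $\R_+\times\R^d$ and the kernel satisfies
\begin{equation}\label{E:phi}
\phi\ge0,\qquad \int_{\R^d}\phi^2=1,\qquad c_\phi:=\int_{|z|\le1}\phi(z)\ud z>0 .
\end{equation}
So $\dot W$ is white in time and has the nonnegative spatial correlation $f=\phi*\phi(-\,\cdot)$. The
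Hamiltonian is of class $C^2$ and, for some $\theta\in(0,1]$,
\begin{equation}\label{E:Hess}
\theta I\le D^2H(q)\le I\qquad\text{for all } q\in\R^d .
\end{equation}
Any $H$ whose Hessian lies between two positive constants is brought to this form by multiplying $h$ by
a constant. We write $L$ for the Legendre transform of $H$.

Following \cite{BK}, we interpret \eqref{E:KPZ} as a \textit{stochastic control problem}. Let $P$ be the
Wiener measure and $X$ the canonical path, with $X_0=0$. A \textit{control} on $[0,T]$ is a law $Q$ of
finite relative entropy $\Ent(Q)$ with respect to $P$. Under such a law
$\mathrm{d}X_r=\alpha_r\ud r+\mathrm{d}B_r$, with $B$ a Brownian motion, and
$\Ent(Q)=\frac12Q\int_0^T|\alpha_r|^2\ud r$; see \cite{Fo}. For a functional $\xi$ of the path, put
\[
\cE(\xi):=\sup_Q\,Q\Big[\xi-\int_0^TL(\alpha_r)\ud r\Big],\qquad\text{and let}\qquad
\cH_{s,t}(X):=\int_s^t\!\!\int_{\R^d}\phi(X_r-z)\,\omega(\mathrm{d}r,\mathrm{d}z).
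\]
The height $h(0,0)$ is then defined as
\begin{equation}\label{E:Y}
Y_T(p):=\cE\big(\beta\cH_{0,T}(X)+p\cdot X_T\big),
\end{equation}
with the noise held fixed in the supremum. There is a unique optimal control $Q^p_T$ (Lemma~\ref{L:E}),
the \textit{generalized directed polymer}. When $h$ is smooth, it is the diffusion with drift
$\nabla H(\nabla h(-r,X_r))$. For $H(q)=|q|^2/2$ it is the usual Gibbs polymer measure.

\begin{definition}\label{D:Loc}
Let $\mu_T^p$ be the law of $X_T$ under $Q_T^p$, and for a probability measure $\mu$ let
$m(\mu):=\sup_x\mu(\{y:|y-x|\le1\})$. The polymer is \textit{localized at slope $p$} if there is a
deterministic $\delta>0$ such that, almost surely,
\[
\liminf_{T\to\infty}\frac1T\int_0^T\one\{m(\mu^p_t)>\delta\}\ud t\ \ge\ \delta .
\]
\end{definition}

Bakhtin and Khanin \cite[Section 3, Conjecture 4]{BK} predicted that the generalized polymer of any
convex Hamiltonian is localized for $d=1,2$, and that for $d\ge3$ it passes from diffusive behavior at
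weak forcing to localization at strong forcing. The weak form of localization that they describe asks
for a ball of mass $\delta$ at arbitrarily large times, so Definition~\ref{D:Loc} implies it. Our goal is
the localization part of this conjecture.

For the Gibbs polymer the problem has a long history. Carmona and Hu \cite{CH} and Comets, Shiga and
Yoshida \cite{CSY} connected localization with the decay of the normalized partition function.
Localization on a set of times of positive density corresponds to a gap between the quenched and
annealed free energies. This gap was established at all temperatures by Comets and Vargas \cite{CV} for
$d=1$ and by Lacoin \cite{La10} for $d=2$. We refer to \cite{BL} for sharp asymptotics, to
\cite{CRW,La11} for Brownian polymers, and to \cite{BS,BC,Va} for finer forms of localization. All of
these works use a partition function that is a sum over paths and has an explicit mean. For other
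Hamiltonians there is no such function. Comparison with the quadratic case does not help either, since
it determines $Y_T$ only up to an error of order $\beta^2T$. For non-quadratic $H$, Bakhtin and Dow
\cite{BD} proved differentiability of the effective Lagrangian, and Le, Doan and Do \cite{LDD} recently
proved universality in the two-dimensional critical window, where the noise strength tends to zero. We
know of no earlier proof of localization at a fixed noise strength, in any dimension, for a Hamiltonian
outside the Cole--Hopf class.

Our argument has a parallel in the work of Chen and Eisenberg \cite{CE} on the nonlinear stochastic heat equation.
Building on \cite{CHu,CK}, they control the long-time behavior of that equation through a \textit{moment
bound that is uniform in time}, which they combine with restarting the equation and averaging in time.
Their bound holds when the coupling is small and
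\begin{equation}\label{E:Ups}
\Upsilon(0):=(2\pi)^{-d}\int_{\R^d}\frac{\widehat f(\mathrm{d}k)}{|k|^2}
=\int_0^\infty\|\phi*G_r\|_{L^2}^2\ud r<\infty ,
\end{equation}
where $G_r$ is the heat kernel. This condition fails for $d\le2$. Our implications run in the opposite
direction. Restarting and averaging show that the absence of localization forces a time-uniform moment
bound. That bound in turn forces an analogue of \eqref{E:Ups}, with $G_r$ replaced by the law of the
increments of the polymer. The main difficulty is in $d=2$, where we must also prove that these
increments are diffusive.

Two further ingredients have precedents. The averaging argument is modeled on those of
\cite{BC,CSY,Va}. We also change the law of the noise along coarse-grained paths, as in
\cite{DGLT,La10}. In those papers the noise is made less favorable in order to bound a fractional moment
from above. Here it is raised in order to bound a moment from below, and no decomposition of a partition
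function is needed.

\subsection{Main results}

The limit $\oH(p):=\lim_{T\to\infty}T^{-1}\E Y_T(p)$ exists and is a finite convex function of $p$
(Lemma~\ref{L:Basic}). Its value is not explicit. We use it to normalize the height, and we consider the
set of slopes with a time-uniform moment bound:
\begin{equation}\label{E:D}
\cD:=\Big\{p\in\R^d:\ \sup_{T>0}\E\exp\big(\theta\,[\,Y_T(p)-T\oH(p)\,]\big)\le1\Big\}.
\end{equation}
Conditions \eqref{E:phi} and \eqref{E:Hess} are assumed throughout the paper.

\begin{theorem}\label{T:Crit}
For every $d\ge1$ and $\beta>0$, the polymer is localized at each slope $p\notin\cD$.
\end{theorem}

The proof is given in Section~\ref{S:Mom}. Our second theorem shows that $\cD$ is small.

\begin{theorem}\label{T:Main}
The set $\cD$ is closed and has the following properties.
\begin{enumerate}[(a)]
\item If $d=1$, then $\cD=\emptyset$ for every $\beta>0$.
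\item For every $d$ there is $\beta_1=\beta_1(d,\theta,\phi)<\infty$ such that $\cD=\emptyset$ for
$\beta\ge\beta_1$.
\item If $d=2$, then $\cD$ has Lebesgue measure zero for every $\beta>0$. It is empty if $H$ is a
quadratic form.
\item If $d\ge3$ and $\beta>0$, then for almost every $p\in\cD$ there is $C<\infty$ such that
\[
\limsup_{T\to\infty}\frac1T\int_0^{T-r}\E\,Q_T^p\big|X_{s+r}-X_s-r\nabla\oH(p)\big|\ud s\le C\sqrt r\,\log r
\qquad\text{for all } r\ge2 .
\]
\end{enumerate}
\end{theorem}

This is proved in Section~\ref{S:Main}. Combining the two theorems gives our answer to the conjecture.

\begin{corollary}\label{C:Loc}
The generalized polymer is localized at every slope if $d=1$, or if $\beta\ge\beta_1$, or if $d=2$ and
$H$ is a quadratic form. If $d=2$, then for every $H$ and every $\beta>0$ it is localized at all slopes
in an open set of full measure. If $d\ge3$, then at almost every slope it is either localized or at most
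diffusive up to a logarithm, in the sense of Theorem~\ref{T:Main}(d).
\end{corollary}

In dimension two we do not exclude the exceptional null set for general $H$. This and the other
differences from the conjecture as stated are listed in Section~\ref{SS:Open}.

\subsection{Outline and notation}

Section~\ref{S:Mom} collects the properties of $\cE$ and proves Theorem~\ref{T:Crit}.
Section~\ref{S:Tilt} contains the change of measure on which the rest depends. Theorem~\ref{T:Main} is
proved in Section~\ref{S:Main}, and Section~\ref{S:Disc} gives examples and comments.

The symbol $\E$ denotes expectation over the noise. For a measure $Q$ we write $Q[\xi]$ or $Q\xi$ for the
integral of $\xi$. If $\Phi$ is a functional of the noise, $\Phi(s,y)$ denotes its value on the shifted
noise $\omega(s+\cdot,y+\cdot)$. All random fields are taken in jointly measurable versions. We let $\LL$
be the space of functionals $\xi$ of the path on a bounded time interval such that $Pe^{k|\xi|}<\infty$
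for all $k$. For a fixed path, $\cH_{s,t}$ is Gaussian with variance $t-s$, so $\cH_{s,t}\in\LL$ almost
surely. For $g\in L^2([0,T]\times\R^d)$, with norm $\|g\|$, put
\[
g[X]:=\int_0^T\!\!\int_{\R^d}\phi(X_r-z)\,g(r,z)\ud z\ud r .
\]
Replacing $\omega$ by $\omega+g$ adds $g[X]$ to $\cH_{0,T}(X)$, and $|g[X]|\le\sqrt T\,\|g\|$. The integer
part $\lfloor x\rfloor$ is taken coordinatewise, and $\log_+:=\max(\log,0)$. We will use the
\textit{entropy inequality} $Q\xi\le\Ent(Q)+\log Pe^{\xi}$.

\section{Moment estimates -- Proof of Theorem~\ref{T:Crit}}\label{S:Mom}

We begin with a normalization. It rests on the shear invariance of the noise, as in \cite{BD,BK}.

\begin{remark}[Change of slope]\label{R:Shear}
Fix $p$, let $v_0=\nabla H(p)$, and put $H_p(q):=H(p+q)-H(p)-v_0\cdot q$. The Legendre transform of $H_p$
is $L(u+v_0)-p\cdot(u+v_0)+H(p)$, and $\omega(r,z+v_0r)$ is again a white noise. Substitute
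$X_r-v_0r$ for $X_r$ in \eqref{E:Y}. One finds that
\[
Y_T(p+a)-T\big(H(p)+a\cdot v_0\big)
\]
is the height at slope $a$ for the Hamiltonian $H_p$ and the sheared noise. The two polymers differ by
the deterministic drift $v_0$. Since $H_p$ also satisfies \eqref{E:Hess}, every statement about a given
slope reduces to the case
\begin{equation}\label{E:Norm}
p=0,\qquad H(0)=0,\qquad\nabla H(0)=0 .
\end{equation}
We assume \eqref{E:Norm} from now on, and we omit the slope from the notation when it is zero. In
particular $\frac12|u|^2\le L(u)\le\frac1{2\theta}|u|^2$.
\end{remark}

We need one result on backward stochastic differential equations.

\begin{theorem}[Briand and Hu {\cite[Corollary 6]{BH}}]\label{T:BH}
Let $H$ be convex with at most quadratic growth, and let $\xi\in\LL$ depend on the path up to time $T$.
Under $P$, the equation
\[
V_r=\xi+\int_r^TH(Z_u)\ud u-\int_r^TZ_u\cdot\mathrm{d}X_u,\qquad 0\le r\le T,
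\]
has a unique adapted solution $(V,Z)$ such that $\sup_r|V_r|\in\LL$ and $\int_0^T|Z|^2$ has all moments.
\end{theorem}

The first part of the next lemma is a standard duality; see \cite{DHR}. The second part replaces the
Cole--Hopf transform.

\begin{lemma}\label{L:E}
Let $\xi,\eta\in\LL$.
\begin{enumerate}[(1)]
\item We have $\cE(\xi)=V_0$, and the supremum is attained at a unique control $Q_\xi$, whose drift is
$\nabla H(Z)$.
\item It holds that
\begin{equation}\label{E:Sand}
\frac1\theta\log Q_\xi\big[e^{\theta\eta}\big]\ \le\ \cE(\xi+\eta)-\cE(\xi)\ \le\ \log Q_\xi\big[e^{\eta}\big].
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Under a control $Q$ with drift $\alpha$, we have
$\mathrm{d}V=Z\cdot\mathrm{d}B+(Z\cdot\alpha-H(Z))\ud r$. Moreover $Z\cdot\alpha-H(Z)\le L(\alpha)$, with
equality exactly when $\alpha=\nabla H(Z)$. The variable $\sup|V|$ is $Q$-integrable by the entropy
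inequality. Stopping when $\int|Z|^2$ reaches $n$ and letting $n\to\infty$, we get
$Q[\xi-\int L(\alpha)]\le V_0$, with equality if and only if $\alpha=\nabla H(Z)$.

It remains to see that this drift defines a control. Let $Q_n$ have drift $\nabla H(Z)$ up to the above
stopping time $\sigma_n$ and no drift afterwards. Then
\[
\Ent(Q_n)\le Q_n\int_0^{\sigma_n}L(\alpha)\ud r=Q_n[V_{\sigma_n}]-V_0
\le\tfrac12\Ent(Q_n)+\tfrac12\log Pe^{2\sup|V|}-V_0 .
\]
So the entropies are bounded, and the densities of $Q_n$ converge in $L^1(P)$ to that of a control with
drift $\nabla H(Z)$. This proves (1).

For (2), let $(V',Z')$ be the solution for $\xi+\eta$, and put $U=V'-V$ and $\zeta=Z'-Z$. Under $Q_\xi$,
\[
\mathrm{d}U=\zeta\cdot\mathrm{d}B-\big(H(Z+\zeta)-H(Z)-\nabla H(Z)\cdot\zeta\big)\ud r .
\]
By \eqref{E:Hess} the bracket lies between $\frac\theta2|\zeta|^2$ and $\frac12|\zeta|^2$. Hence
$e^{\theta U}$ is a positive local supermartingale, which gives the lower bound in \eqref{E:Sand}. That
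bound, applied to $\theta^{-1}\sup|U|\in\LL$, shows that $e^{\sup|U|}$ is $Q_\xi$-integrable. The local
submartingale $e^U$ is therefore a submartingale, which gives the upper bound.
\end{proof}

Taking $\xi=0$, for which $Q_\xi=P$, we obtain $P\eta\le\cE(\eta)\le\log Pe^\eta$. Let $\Q_T$ denote the
joint law of the noise and the path, that is, $\Q_T[\,\cdot\,]=\E\,Q_T[\,\cdot\,]$.

\begin{lemma}\label{L:Basic}
\begin{enumerate}[(1)]
\item For all $t,\tau>0$, almost surely,
\begin{equation}\label{E:Restart}
Y_{t+\tau}-Y_t\ \ge\ \frac1\theta\log\int_{\R^d}e^{\theta Y_\tau(t,y)}\,\mu_t(\mathrm{d}y),
\end{equation}
where $Y_\tau(t,y)$ is $Y_\tau$ evaluated on the shifted noise.
\item The variable $Y_T$ has all exponential moments. The limit $\oH$ exists and is finite and convex, and
$Y_T/T\to\oH(0)$ almost surely along any arithmetic progression. In particular,
\[
J_T:=T\oH(0)-\E Y_T=o(T).
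\]
\item The drift of the polymer satisfies $\Q_T\int_0^T|\alpha_r|^2\ud r\le4\beta^2T$.
\end{enumerate}
\end{lemma}

\begin{proof}
Solve the backward equation for $\beta\cH_{0,t+\tau}$ first on $[t,t+\tau]$ and then on $[0,t]$. By
uniqueness, $Y_{t+\tau}=\cE(\beta\cH_{0,t}+Y_\tau(t,X_t))$. Now (1) follows from \eqref{E:Sand}.

The field $Y_\tau(t,\cdot)$ is independent of $\mu_t$. So (1) and Jensen's inequality show that $\E Y_T$ is
superadditive, while $0\le\E Y_T\le\beta^2T/2$. Thus $\oH(0)$ exists, and so does $\oH(p)$ by
Remark~\ref{R:Shear}. Convexity is inherited from $Y_T(p)$, which is a supremum of affine functions of
$p$. Since $|Y_T(\omega+g)-Y_T(\omega)|\le\beta\sqrt T\|g\|$, Gaussian concentration bounds the probability
that $|Y_T-\E Y_T|>u$ by $2e^{-u^2/(2\beta^2T)}$. This gives the rest of (2).

Finally, with $\xi=\beta\cH_{0,T}$,
\[
\Ent(Q_T)\le Q_T\int_0^T L(\alpha)\ud r=Q_T\xi-\cE(\xi)\le\tfrac12\Ent(Q_T)+\tfrac12\log Pe^{2\xi}-P\xi .
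\]
Taking expectations gives $\E\Ent(Q_T)\le2\beta^2T$, which is (3).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:Crit}]
Since $0\notin\cD$, there are $\tau,\varepsilon>0$ with
$\theta^{-1}\log\E e^{\theta Y_\tau}=\tau\oH(0)+2\varepsilon$. Write $U(y)=Y_\tau(0,y)$. For a deterministic
probability measure $\mu$, put
\[
A(\mu):=\frac1\theta\log\int e^{\theta U}\ud\mu,\qquad a(\mu):=\E A(\mu).
\]
We have $\int U\ud\mu\le A(\mu)\le\theta^{-1}\int e^{\theta U}\ud\mu$. Hence $A(\mu)$ is bounded in $L^2$
uniformly in $\mu$, and $a(\mu)\ge\E Y_\tau\ge0$.

\medskip\noindent\textbf{Step 1.} We claim that there is $\delta>0$ such that $m(\mu)\le\delta$ implies
$a(\mu)\ge\tau\oH(0)+\varepsilon$. Take any sequence with $m(\mu_j)\to0$, and fix $K>0$. The spatial shifts
of white noise are mixing, so the covariance of $e^{\theta U(y)}\wedge K$ and $e^{\theta U(y')}\wedge K$ tends
to zero as $|y-y'|\to\infty$. Also $\mu_j^{\otimes2}(|y-y'|\le R)\to0$ for each $R$. Therefore
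\[
\int(e^{\theta U}\wedge K)\ud\mu_j\longrightarrow\E[e^{\theta Y_\tau}\wedge K]\qquad\text{in }L^2 .
\]
By uniform integrability, $\liminf_ja(\mu_j)\ge\theta^{-1}\log\E[e^{\theta Y_\tau}\wedge K]$. Letting
$K\to\infty$ proves the claim. Thus, with $b:=\tau\oH(0)+\varepsilon>0$,
\[
a(\mu)\ge b-b\,\one\{m(\mu)>\delta\}\qquad\text{for every }\mu .
\]

\noindent\textbf{Step 2.} Fix $o\in(0,\tau]$ and let $t_k=o+k\tau$. Given the noise up to time $t_k$, the
right-hand side of \eqref{E:Restart} at $t=t_k$ has mean $a(\mu_{t_k})$ and bounded variance. It is
measurable with respect to the noise up to time $t_{k+1}$. The strong law for martingales and
Lemma~\ref{L:Basic}(2) give, almost surely,
\[
\tau\oH(0)\ \ge\ \limsup_{n\to\infty}\frac1n\sum_{k<n}a(\mu_{t_k})
\ \ge\ b-b\,\liminf_{n\to\infty}\frac1n\sum_{k<n}\one\{m(\mu_{t_k})>\delta\}.
\]
So the last lower limit is at least $\varepsilon/b$. Integrate over $o$, using Fubini's theorem and Fatou's
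lemma, and replace $\delta$ by $\min(\delta,\varepsilon/b)$. This proves Theorem~\ref{T:Crit}.
\end{proof}

\section{A tilting lemma}\label{S:Tilt}

When $0\in\cD$, raising the noise near the polymer cannot gain much more than it costs. The cost has two
parts: the energy of the shift, and the entropy needed to say where it is placed.

We call a random function $g(r,z)$ on $[0,T]\times\R^d$ \textit{adapted} if $g(r,\cdot)$ is measurable with
respect to the noise on $[r,\infty)\times\R^d$. This is the usual notion for the physical time $t=-r$.

\begin{lemma}[Tilting lemma]\label{L:Tilt}
Assume $0\in\cD$. Let $\pi$ be a probability measure on a countable set of labels. For each label $\gamma$,
let $g^\gamma$ be adapted with $\|g^\gamma\|^2\le\kappa$, where $\kappa$ is a constant. Let
$\boldsymbol\gamma$ be a label that depends measurably on the noise and the path. Then
\begin{equation}\label{E:Tilt}
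\theta\beta\,\Q_T\,g^{\boldsymbol\gamma}[X]\ \le\ 2\,\Q_T\big[-\log\pi(\boldsymbol\gamma)\big]+\kappa+\theta J_T .
\end{equation}
\end{lemma}

\begin{proof}
Let $M^\gamma$ be the It\^o integral of $g^\gamma$ against $\omega$, taken in the direction of decreasing $r$.
Put
\begin{align*}
U^\gamma&:=\pi(\gamma)\exp\Big(\theta\big(Y_T-T\oH(0)\big)+\theta\beta\,g^\gamma[X]-M^\gamma-\tfrac12\|g^\gamma\|^2\Big),\\
V^\gamma&:=\pi(\gamma)\exp\Big(M^\gamma-\tfrac12\|g^\gamma\|^2\Big).
\end{align*}
Clearly $\Q_TV^\gamma=\pi(\gamma)$. By \eqref{E:Sand},
\[
e^{\theta Y_T(\omega)}\,Q_T\big[e^{\theta\beta g^\gamma[X]}\big]\le e^{\theta Y_T(\omega+g^\gamma)} .
\]
By Girsanov's theorem, $\omega+g^\gamma$ is a white noise under the density
$\exp(-M^\gamma-\frac12\|g^\gamma\|^2)$. Since $0\in\cD$, it follows that
\[
\Q_TU^\gamma\le\pi(\gamma)\,\E e^{\theta(Y_T-T\oH(0))}\le\pi(\gamma).
\]
Summing over $\gamma$ shows that $\Q_TU^{\boldsymbol\gamma}\le1$ and $\Q_TV^{\boldsymbol\gamma}\le1$. By the
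Cauchy--Schwarz and Jensen inequalities, $\Q_T\log(U^{\boldsymbol\gamma}V^{\boldsymbol\gamma})\le0$. The
stochastic integrals cancel in the product, and what remains is \eqref{E:Tilt}.
\end{proof}

Our first application raises the noise by a constant in a tube. For $\tau>0$, let $X^\tau$ be the
piecewise linear interpolation of $X$ at the times $\tau\Z$.

\begin{lemma}\label{L:Tube}
Assume $0\in\cD$. Let $T=n\tau$ and $R\ge1$, and suppose that
\[
\frac1T\,\Q_T\int_0^T|X_s-X^\tau_s|^2\ud s\le\frac{R^2}2 .
\]
Then, with $C$ depending only on $d$, $\theta$ and $\phi$,
\begin{equation}\label{E:Tube}
\frac{\beta^2\tau}{R^d}\le C\Big[1+\log\Big(1+\frac{\beta\tau+\sqrt\tau}{R}\Big)+\frac{\tau|J_T|}T\Big].
\end{equation}
\end{lemma}

\begin{proof}
The labels are sequences $(y_0,\dots,y_n)$ in $\Z^d$ with $y_0=0$. Under $\pi$ the increments are
independent, with law proportional to $(1+|z|)^{-d-1}$. The label of a path is
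$y_i=\lfloor X_{i\tau}/R\rfloor$. By Lemma~\ref{L:Basic}(3), the average over $i$ of
$\Q_T|X_{(i+1)\tau}-X_{i\tau}|$ is at most $\sqrt{d\tau}+2\beta\tau$. Jensen's inequality gives
\[
\Q_T[-\log\pi(\boldsymbol\gamma)]\le Cn\Big[1+\log\Big(1+\frac{\beta\tau+\sqrt\tau}R\Big)\Big].
\]
Let $y(s)$ be the polygon with $y(i\tau)=Ry_i$, and take
$g^\gamma(s,z)=\varepsilon\one\{|z-y(s)|\le(2+\sqrt d)R\}$. Then $\kappa=C_d\,\varepsilon^2R^dT$.

For the label of the path we have $|y(s)-X^\tau_s|\le\sqrt dR$. So the tube contains the unit ball around
$X_s$ whenever $|X_s-X_s^\tau|\le R$. By Chebyshev's inequality this happens for at least half of the
time on average, and hence $\Q_Tg^{\boldsymbol\gamma}[X]\ge\varepsilon c_\phi T/2$. Choose
$\varepsilon=\theta\beta c_\phi/(4C_dR^d)$ in \eqref{E:Tilt} and divide by $n$.
\end{proof}

\section{Failure of the moment bound -- Proof of Theorem~\ref{T:Main}}\label{S:Main}

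The functions $Y_T(p)$ and $\oH(p)$ are finite and convex in $p$, hence continuous. By Fatou's lemma,
$\cD$ is closed.

\subsection{Proof of parts (a) and (b) of Theorem~\ref{T:Main}}

Suppose that $0\in\cD$. Split $X$ into its Brownian part and its drift. On an interval of length $\sigma$,
the drift part differs from its chord by at most the integral of $|\alpha|$ over the interval. Hence
Lemma~\ref{L:Basic}(3) gives, whenever $T\in\sigma\Z$,
\begin{equation}\label{E:Chord}
\frac1T\,\Q_T\int_0^T|X_s-X_s^\sigma|^2\ud s\le d\sigma+8\beta^2\sigma^2 .
\end{equation}

\begin{proof}[Proof of part (b)]
Let $\beta\ge1$. By \eqref{E:Chord}, Lemma~\ref{L:Tube} applies with $\tau=1/\beta$ and $R^2=2(d+8)$.
Letting $T\to\infty$ in \eqref{E:Tube} gives $\beta\le C(d,\theta,\phi)$. This bound does not depend on the
slope at which we normalized, so $\cD$ is empty for larger $\beta$.
\end{proof}

\begin{proof}[Proof of part (a)]
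We look for a scale on which the path is nearly straight. Fix an integer $N\ge2$, and let $T$ be a multiple
of $N^{N^2}$. For $0\le k\le N^2$, put
\[
e_k:=\frac1T\,\Q_T\int_0^T\big|\dot X^{N^k}_s\big|^2\ud s .
\]
Then $e_0\le2+8\beta^2$. The derivative $\dot X^{N^k}$ is an orthogonal projection of $\dot X^{N^{k-1}}$ in
$L^2[0,T]$. So for some $k$ with $1\le k\le N^2$, and with $\tau=N^k$,
\[
\frac1T\,\Q_T\int_0^T\big|\dot X^{\tau/N}_s-\dot X^{\tau}_s\big|^2\ud s=e_{k-1}-e_k\le\frac{2+8\beta^2}{N^2}.
\]
The two polygons agree on $\tau\Z$. Their mean square distance is therefore at most
$(2+8\beta^2)(\tau/N)^2$. Combining this with \eqref{E:Chord} for $\sigma=\tau/N\ge1$, we see that
Lemma~\ref{L:Tube} applies with
\[
R=c_\beta\,\tau/N,\qquad c_\beta:=2\sqrt{3+16\beta^2}.
\]
Note that $(\beta\tau+\sqrt\tau)/R\le N$. The scale $\tau$ may depend on $T$, but it is at most $N^{N^2}$.
Letting $T\to\infty$ in \eqref{E:Tube} gives $\beta^2N/c_\beta\le C(1+\log(1+N))$, which is false for large
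$N$.
\end{proof}

\subsection{Proof of parts (c) and (d) of Theorem~\ref{T:Main}}

Throughout this subsection $d\ge2$, $0\in\cD$, and $v\in\R^d$ is fixed. Constants $C$ may now depend on
$\beta$ and $v$ as well, but not on $\tau$, $R$ or $T$. Under $\Q_T$ we set $X_s=0$ for $s<0$, and we continue
the path after time $T$ as an independent Brownian motion. For random variables $F_s$ indexed by $s$, write
\[
\langle F_s\rangle:=\limsup_{T\to\infty}\frac1T\int_0^T\Q_TF_s\ud s .
\]
Put
\[
\Delta(s,r):=|X_{s+r}-X_s-vr|,\qquad \ell(r):=\langle\Delta(s,r)\rangle .
\]
By Lemma~\ref{L:Basic}(3), for $r\le\tau\le T$,
\begin{equation}\label{E:Apriori}
\frac1T\int_{-\tau}^T\Q_T\Delta(s,r)\ud s\le C(\sqrt r+r),
\end{equation}
and for fixed $\tau$ the times $s<0$ contribute $O(T^{-1/2})$. The next two results assume that
\begin{equation}\label{E:Scale}
\tau\ge1,\qquad R\ge\sqrt\tau,\qquad\text{and}\qquad\ell(r)\le R\quad\text{for all } r\le\tau .
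\end{equation}

The following proposition is the central estimate. It bounds how atypical the noise seen from the polymer
can be. For $d=2$ and $R$ of order $\sqrt\tau$, the bound does not depend on $\tau$.

\begin{proposition}\label{P:Info}
Assume \eqref{E:Scale}. Let $\Xi\ge0$ be a functional of the noise on $[0,\tau]\times\R^d$ with
$\E\Xi\le1$. Then
\[
\big\langle\log_+\Xi(s,X_s)\big\rangle\le\log(R^d/\tau)+C .
\]
\end{proposition}

\begin{proof}
For $z\in\Z^d$, let $\Xi_z(s)$ be the integral of $\Xi(s,\cdot)$ over the cube $z+[0,1)^d$. Write
$z_s=\lfloor X_s\rfloor$.

\medskip\noindent\textbf{Step 1.} We first pass from $\Xi$ to its cube averages. Fix the noise and let
$\rho(y)=\Xi(s,y)/\Xi_{\lfloor y\rfloor}(s)$, with $0/0=0$. The integral of $\rho$ over each cube is at most
one. Under $P$, given the path up to time $(s-1)_+$, the mean of $1+\rho(X_s)$ is thus at most
$C(s\wedge1)^{-d/2}$. The entropy inequality for the conditional laws gives
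\[
Q_T\log(1+\rho(X_s))\le\frac12Q_T\int_{(s-1)_+}^s|\alpha_r|^2\ud r+\log\big(C(s\wedge1)^{-d/2}\big).
\]
By Lemma~\ref{L:Basic}(3), the time average of the expectation of the right-hand side is bounded. It is
therefore enough to prove the proposition with $\Xi_{z_s}(s)$ in place of $\Xi(s,X_s)$.

\medskip\noindent\textbf{Step 2.} We define the labels. Fix an offset $o\in(-\tau,0]$. Let $s_i=o+i\tau$ and
$I_i=[s_i,s_{i+1})\cap[0,T]$ for $0\le i<n$, where $n\le T/\tau+2$ is the number of indices with $s_i<T$. For a
sequence $\mathbf y=(y_i)$ in $\Z^d$, $s\in I_i$ and $z\in\Z^d$, put
\[
w(s,z):=\Big(1+\frac{|z-vs-Ry_i|}R\Big)^{d+1},\qquad
S_i:=\frac1{\tau R^d}\int_{I_i}\sum_{z\in\Z^d}\frac{\Xi_z(s)}{w(s,z)}\ud s .
\]
A label is a pair $\gamma=(\mathbf y,\mathbf k)$, where the $k_i$ are nonnegative integers. Let $\pi_1$ be the
law under which the increments $y_i-y_{i-1}$, with $y_{-1}=0$, are independent with law proportional to
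$e^{-|z|}$. Let $\pi(\gamma)=\pi_1(\mathbf y)\prod_i2^{-k_i-1}$. The random label $\boldsymbol\gamma$ is given by
\[
y_i=\Big\lfloor\frac{X_{s_i}-vs_i}R\Big\rfloor,\qquad k_i=\big\lceil\log(1+S_i)\big\rceil .
\]
Set $\mathcal N:=n+\Q_T[-\log\pi_1(\mathbf y)]$.

For a deterministic $\mathbf y$ we have $\E S_i\le C$, and $S_i$ depends only on the noise in the time interval
$[s_i,s_{i+2}]$. So the $S_i$ with even $i$ are independent. Bounding the term of the random label by the
sum over all $\mathbf y$, we get
\[
\Q_T\Big[\pi_1(\mathbf y)\prod_{i\text{ even}}(1+S_i)\Big]\le C^n .
\]
The same holds for odd $i$. By Jensen's inequality,
\begin{equation}\label{E:Label}
\Q_T\sum_ik_i\le C\mathcal N,\qquad\text{and hence}\qquad\Q_T[-\log\pi(\boldsymbol\gamma)]\le C\mathcal N .
\end{equation}

\noindent\textbf{Step 3.} We raise the noise where $\Xi$ is large. For a label $\gamma$ and $s\in I_i$, put
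\[
\psi(s,z):=\log_+\Big(\frac{\tau}{R^d}\cdot\frac{\Xi_z(s)}{w(s,z)\,e^{k_i}}\Big),\qquad
g^\gamma(s,x):=\frac1\tau\sum_{z\in\Z^d}\psi(s,z)\,\one\{|x-z|\le1+\sqrt d\}.
\]
We modify $g^\gamma$ by setting it to zero at those $s\in I_i$ for which
$\int_{I_i\cap[s,\infty)}\sum_z\psi^2>\tau^2$. Then $g^\gamma$ is adapted and $\|g^\gamma\|^2\le Cn$. Since
$(\log_+u)^2\le u$,
\[
\int_{I_i}\sum_z\psi(s,z)^2\ud s\le\tau^2e^{-k_i}S_i .
\]
For the label $\boldsymbol\gamma$ the right-hand side is at most $\tau^2$, so the modification has no effect.
Consequently
\[
g^{\boldsymbol\gamma}[X]\ge\frac{c_\phi}\tau\int_0^T\psi(s,z_s)\ud s .
\]
Lemma~\ref{L:Tilt} and \eqref{E:Label} now give
\begin{equation}\label{E:psi}
\Q_T\int_0^T\psi(s,z_s)\ud s\le C\tau\big(\mathcal N+|J_T|\big).
\end{equation}

\noindent\textbf{Step 4.} For the label $\boldsymbol\gamma$ and $s\in I_i$, the definition of $\psi$ gives
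\begin{align*}
\log_+\Xi_{z_s}(s)&\le\log(R^d/\tau)+\psi(s,z_s)+k_i+\log w(s,z_s),\\
\log w(s,z_s)&\le C+C\,\Delta(s_i,s-s_i)/R .
\end{align*}
Integrating over $s$ and using \eqref{E:Label} and \eqref{E:psi}, we obtain
\begin{align*}
\Q_T\int_0^T\log_+\Xi_{z_s}(s)\ud s\le{}&T\log(R^d/\tau)+CT+C\tau(\mathcal N+|J_T|)\\
&+\frac CR\sum_i\int_0^\tau\Q_T\Delta(s_i,r)\ud r .
\end{align*}
Moreover $\mathcal N\le Cn+C\tau+R^{-1}\sum_i\Q_T\Delta(s_i,\tau)$. Now average over the offset $o$. This turns
each sum $\sum_i\Delta(s_i,r)$ into $\tau^{-1}\int_{-\tau}^T\Delta(s,r)\ud s$. By \eqref{E:Scale},
\eqref{E:Apriori} and Fatou's lemma, the averages of $\tau\mathcal N$ and of the last term are at most
$CT+o(T)$. Since $J_T=o(T)$, this proves the proposition.
\end{proof}

Next we combine this estimate with the optimality of the polymer. For a deterministic functional $F\in\LL$
of the path on $[0,\tau]$, let $Y^F:=\cE(\beta\cH_{0,\tau}+F)$.

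\begin{lemma}\label{L:Block}
Assume \eqref{E:Scale}. For every such $F$ and every $\lambda>0$,
\[
\lambda\,\big\langle F(X_{s+\cdot}-X_s)\big\rangle\le\log\E e^{\lambda(Y^F-\tau\oH(0))}+\log(R^d/\tau)+C .
\]
\end{lemma}

\begin{proof}
Let $\Gamma_{a,b}:=\beta\cH_{a,b}-\int_a^bL(\alpha_r)\ud r$ be the gain of the path during $[a,b]$. Given the
noise and the path up to time $s$, the law of the increments on $[s,s+\tau]$ is a control. So the definition
of $\cE$ gives
\begin{equation}\label{E:Opt}
\Q_T\big[\Gamma_{s,s+\tau}+F(X_{s+\cdot}-X_s)\big]\le\Q_T\,Y^F(s,X_s).
\end{equation}
By additivity of $\Gamma$,
\[
\int_0^T\Gamma_{s,s+\tau}\ud s=\int_0^\tau\big(\Gamma_{0,T}-\Gamma_{0,r}+\Gamma_{T,T+r}\big)\ud r .
\]
Here $\Q_T\Gamma_{0,T}=\E Y_T$, $\Q_T\Gamma_{0,r}\le\E Y_r\le\beta^2r/2$ and $\Q_T\Gamma_{T,T+r}=0$. Therefore
\[
\liminf_{T\to\infty}\frac1T\int_0^T\Q_T\Gamma_{s,s+\tau}\ud s\ge\tau\oH(0).
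\]
With \eqref{E:Opt}, this yields $\langle F(X_{s+\cdot}-X_s)\rangle\le\langle Y^F(s,X_s)-\tau\oH(0)\rangle$. It
remains to apply Proposition~\ref{P:Info} to $\Xi=e^{\lambda Y^F}/\E e^{\lambda Y^F}$.
\end{proof}

\begin{proof}[Proof of parts (c) and (d)]
Almost every point of $\cD$ is a Lebesgue density point of $\cD$. By Alexandrov's theorem \cite{EG}, the
convex function $\oH$ has a second-order Taylor expansion at almost every point. Take a slope in $\cD$ with
both properties, and normalize it to zero. With $v:=\nabla\oH(0)$, there is $M<\infty$ such that
\begin{equation}\label{E:Alex}
\oH(a)-\oH(0)-v\cdot a\le M|a|^2\qquad\text{for }|a|\le1 .
\end{equation}
From here on, constants may depend on the chosen slope.

\medskip\noindent\textbf{Step 1.} We bound the displacement. Let $e_1,\dots,e_d$ be the standard basis. By the
density property, there is $\tau_0\ge4$ such that for $\tau\ge\tau_0$ each of the $2d$ balls of radius
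$(4d\tau)^{-1/2}$ around the points $\pm e_i/\sqrt\tau$ meets $\cD$. Choose a point of $\cD$ in each ball, and
call the resulting set $\mathcal A$. Then $|a|\le2/\sqrt\tau$ for $a\in\mathcal A$, and
\[
F(X):=\theta\max_{a\in\mathcal A}a\cdot(X_\tau-v\tau)\ \ge\ \frac{\theta\,|X_\tau-v\tau|}{2\sqrt{d\tau}} .
\]
We use first the upper and then the lower bound in \eqref{E:Sand}:
\begin{align*}
Y^F&\le Y_\tau(0)+\log\sum_{a\in\mathcal A}Q_\tau\big[e^{\theta a\cdot(X_\tau-v\tau)}\big]\\
&\le\log(2d)+(1-\theta)\,Y_\tau(0)+\theta\max_{a\in\mathcal A}\big(Y_\tau(a)-\tau\,a\cdot v\big).
\end{align*}
By \eqref{E:Alex},
\[
Y^F-\tau\oH(0)\le\log(2d)+4M+\max_{a\in\mathcal A\cup\{0\}}\big(Y_\tau(a)-\tau\oH(a)\big).
\]
All slopes in this maximum belong to $\cD$, so $\E e^{\theta(Y^F-\tau\oH(0))}\le C$. Lemma~\ref{L:Block} shows
that, for $\tau\ge\tau_0$ and any $R$ satisfying \eqref{E:Scale},
\begin{equation}\label{E:Self}
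\frac{\ell(\tau)}{\sqrt\tau}\le C\big(1+\log(R^d/\tau)\big).
\end{equation}

For $t\ge1$, let $K(t):=\max\{1,\sup_{0<r\le t}\ell(r)/\sqrt r\}$, which is finite by \eqref{E:Apriori}. For
$\tau\in[\tau_0,t]$, apply \eqref{E:Self} with $R=K(t)\sqrt\tau$. For $\tau<\tau_0$, use \eqref{E:Apriori}. This
gives
\[
K(t)\le C\big(1+\log K(t)+(d-2)\log t\big),\qquad\text{and hence}\qquad K(t)\le C\big(1+(d-2)\log t\big).
\]
For $d\ge3$ this is part (d). For $d=2$ it gives a constant $K\ge1$ such that
\begin{equation}\label{E:Diff}
\ell(r)\le K\sqrt r\qquad\text{for all }r>0 .
\end{equation}

\noindent\textbf{Step 2.} Let $d=2$. We derive the analogue of \eqref{E:Ups}. Let $\tau>1$, and let $g$ be a
deterministic function on $[0,\tau]\times\R^2$ with $\|g\|=1$. For $F(X)=\beta g[X]$ we have
$Y^F=Y_\tau(\omega+g)$. By the Cameron--Martin formula, the Cauchy--Schwarz inequality and $0\in\cD$,
\[
\E e^{\frac\theta2(Y^F-\tau\oH(0))}
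=\E\Big[e^{\frac\theta2(Y_\tau-\tau\oH(0))}\,e^{\int g\ud\omega-\frac12}\Big]\le e^{1/2}.
\]
By \eqref{E:Diff}, Lemma~\ref{L:Block} applies with $R=K\sqrt\tau$. Taking $\lambda=\theta/2$, we get
\begin{equation}\label{E:Green}
\big\langle g[X_{s+\cdot}-X_s]\big\rangle\le C\qquad\text{for all }\tau>1\text{ and all }g\text{ with }\|g\|=1 .
\end{equation}

\noindent\textbf{Step 3.} We show that \eqref{E:Diff} and \eqref{E:Green} are incompatible. Let
\[
g_0(r,z):=\frac1r\,\one\{1\le r\le\tau,\ |z-vr|\le3K\sqrt r\},\qquad\text{so that}\qquad\|g_0\|^2=9\pi K^2\log\tau .
\]
If $1\le r\le\tau$ and $\Delta(s,r)\le2K\sqrt r$, then $g_0(r,\cdot)=1/r$ on the unit ball around $X_{s+r}-X_s$.
By \eqref{E:Diff} and Markov's inequality, the time-averaged probability of this event has lower limit at
least $1/2$. Fatou's lemma gives $\langle g_0[X_{s+\cdot}-X_s]\rangle\ge\frac12c_\phi\log\tau$. Applying
\eqref{E:Green} to $g=g_0/\|g_0\|$ yields $\sqrt{\log\tau}\le C$ for all $\tau>1$, a contradiction.

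Thus for $d=2$ no slope has the two properties chosen at the start of the proof, and $\cD$ is a null set. If
$H$ is a quadratic form, then $H_p$ in Remark~\ref{R:Shear} does not depend on $p$. So $\cD$ is either empty or
all of $\R^2$, and it must be empty. This completes the proof of Theorem~\ref{T:Main}.
\end{proof}

\section{Discussion and examples}\label{S:Disc}

\subsection{The quadratic Hamiltonian and the condition of Chen and Eisenberg}

Let $H(q)=|q|^2/2$ and $\theta=1$. Both inequalities in \eqref{E:Sand} are then equalities. The variable
$e^{Y_T-\beta^2T/2}$ is the solution of the parabolic Anderson model with constant initial data, and it has mean
one. So $0\in\cD$ exactly when $\oH(0)=\beta^2/2$, that is, when the quenched and annealed free energies agree.
In this case parts (a) and (c) of Theorem~\ref{T:Main} give back the Brownian form of the results of
\cite{CV,La10}. The set $\cD$ is thus a substitute for the high-temperature phase that makes sense when no
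annealed free energy is available.

The conditions of \cite{CE} read $\Upsilon(0)<\infty$ and $128\beta^2\Upsilon(0)<1$. Under them the martingale
$e^{Y_T-\beta^2T/2}$ is bounded in $L^2$, so $\cD=\R^d$. Hence for $d\ge3$ a restriction on $\beta$ in part (b) is
necessary. Note also that if $X$ is a Brownian motion, the supremum of the mean of $g[X]$ over all $\tau$ and all
$\|g\|=1$ equals $\Upsilon(0)^{1/2}$. This is the sense in which \eqref{E:Green} is the analogue of \eqref{E:Ups}.

\subsection{Hamiltonians without a Cole--Hopf transform}

\begin{example}[Anisotropic KPZ equation]
Let $d=2$ and $H(q)=\frac12(\lambda_1q_1^2+\lambda_2q_2^2)$ with $\lambda_1,\lambda_2>0$. Unless
$\lambda_1=\lambda_2$, no linear change of coordinates makes both $H$ and the Laplacian isotropic. Wolf \cite{Wo}
predicted from a renormalization group computation that the equation flows to strong coupling whenever
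$\lambda_1\lambda_2>0$. By Corollary~\ref{C:Loc}, its polymer is localized for all $\lambda_1,\lambda_2>0$, all
$\beta>0$ and all slopes.
\end{example}

\begin{example}[A non-quadratic growth law]
The function $H(q)=\frac14|q|^2+\frac12\sqrt{1+|q|^2}$ satisfies \eqref{E:Hess} with $\theta=1/2$. Its polymer is
localized at all slopes for $d=1$ and at almost all slopes for $d=2$, however weak the noise.
\end{example}

\subsection{Intermittency of every order}

Condition \eqref{E:Hess} remains true when $\theta$ is decreased. This has the following consequence.

\begin{proposition}
Let $\beta>0$. For every $p$ if $d=1$, and for almost every $p$ if $d=2$,
\[
\liminf_{T\to\infty}\frac1T\log\E e^{\lambda Y_T(p)}>\lambda\oH(p)\qquad\text{for all }\lambda>0 .
\]
\end{proposition}

\begin{proof}
By Jensen's inequality it suffices to take $\lambda=\theta/k$ with $k$ a positive integer. Apply
Theorem~\ref{T:Main} with $\lambda$ in place of $\theta$. For the stated slopes there is then $\tau$ with
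$\E e^{\lambda Y_\tau(p)}>e^{\lambda\tau\oH(p)}$. Normalize $p$ to zero. By \eqref{E:Restart}, again with $\lambda$
in place of $\theta$, the function $T\mapsto\E e^{\lambda Y_T}$ is supermultiplicative. It is also at least one, and
the claim follows.
\end{proof}

\subsection{What remains of the conjecture}\label{SS:Open}

The conjecture in \cite{BK} is stated for all convex Hamiltonians whose Lagrangian grows superlinearly, and for
more general forcing. We have used both bounds in \eqref{E:Hess}, and the Gaussian structure of the noise. We
have not treated the diffusive behavior at weak forcing in $d\ge3$. Nor do we prove the stronger picture
described in \cite{BK}, in which the quenched variance of the endpoint stays bounded.

For $d=2$ and non-quadratic $H$, our theorem does not say whether a prescribed slope, such as $p=0$, is
exceptional. Equivalently, it proves localization from flat initial data for the Hamiltonians $H(p+\cdot)$, with
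$p$ in an open set of full measure. The restriction enters only through the proof of \eqref{E:Diff}. Any other
proof of that diffusive bound at a slope of $\cD$ would exclude the slope, by Steps 2 and 3 above.

\end{document}
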